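\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\mP}{\mathbb P}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\mR}{\mathbb R}
\newcommand{\pc}{p_{\rm c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}{\boldsymbol a}
\newcommand{\bv}{\boldsymbol b}
\newcommand{\cv}{\boldsymbol c}
\newcommand{\ov}{\boldsymbol o}
\newcommand{\uv}{\boldsymbol u}
\newcommand{\vv}{\boldsymbol v}
\newcommand{\wv}{\boldsymbol w}
\newcommand{\xv}{\boldsymbol x}
\newcommand{\yv}{\boldsymbol y}
\newcommand{\zv}{\boldsymbol z}
\newcommand{\dd}{{\rm d}}

\title{The limit distribution for long-range oriented percolation:\\
arbitrary spread, and the upper-critical dimension}
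\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen and Sakai proved a stable limit theorem for the two-point function of
long-range oriented percolation with index $\alpha$, assuming that
$d>2(\alpha\wedge2)$ and that the model is sufficiently spread out. We remove the
spread-out assumption at the critical point whenever $d>2\alpha$, which is their
whole range if $\alpha\le2$. Below the critical point we remove both assumptions.
We also treat spread-out models at the upper-critical dimension $d=2\alpha<4$. There
the expected number of vertices reached at time $n$ is asymptotic to a multiple of
$(\log n)^{1/7}$, and the stable limit holds on the spatial scale
$(n(\log n)^{1/7})^{1/\alpha}$. The proofs do not use the lace expansion. They rest
on a pointwise differential inequality for the two-point function with respect to a
cut-off on the bond length.
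\end{abstract}

\section{Introduction and the main results}

Let $D$ be a $\mZ^d$-symmetric probability distribution on $\mZ^d$, and let
$0<p\le\|D\|_\infty^{-1}$. The oriented bonds $((x,n),(y,n+1))$ are independently
occupied with probabilities $pD(y-x)$. We write $(x,l)\to(y,n)$ if an oriented path of
occupied bonds, possibly of length zero, leads from $(x,l)$ to $(y,n)$. Put
\[
Z_p(k;n)=\sum_{x\in\mZ^d}e^{ik\cdot x}\,\mP_p\big((o,0)\to(x,n)\big),\qquad
\chi_p=\sum_{n\ge0}Z_p(0;n).
\]
Let $\pc=\sup\{p:\chi_p<\infty\}\ge1$, and let $m_p$ be the radius of convergence of
$\sum_nZ_p(0;n)m^n$. Since $Z_p(0;n)$ is submultiplicative in $n$ and continuous in
$p$, we have $Z_p(0;n)\ge m_p^{-n}$, $\chi_{\pc}=\infty$, and $m_p>1$ for $p<\pc$.

We make two assumptions on $D$. The first is that, for some $\alpha>0$ and $L\ge1$,
\begin{equation}\label{tail}
c_1L^\alpha|x|^{-d-\alpha}\le D(x)\le c_2L^\alpha|x|^{-d-\alpha}
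\qquad\text{for all large }|x|,
\end{equation}
where $c_1,c_2>0$. The second is that, for some $v_\alpha\in(0,\infty)$,
\begin{equation}\label{valpha}
1-\hat D(k)\underset{k\to0}\sim
\begin{cases}v_\alpha|k|^{\alpha\wedge2}&(\alpha\ne2),\\
v_2|k|^2\log\frac1{|k|}&(\alpha=2).\end{cases}
\end{equation}
The models of Chen and Sakai \cite{CS1,CS2}, where $D(x)\propto h(x/L)$ and $L$ is the
spread-out parameter, satisfy both. By $L\gg1$ we mean that $L$ exceeds a number
depending on $d,\alpha,c_1,c_2$. Let
\[
k_n=k\times\begin{cases}(v_\alpha n)^{-1/(\alpha\wedge2)}&(\alpha\ne2),\\
(v_2n\log\sqrt n)^{-1/2}&(\alpha=2).\end{cases}
\]
The main theorem of \cite{CS2} states that, for $d>2(\alpha\wedge2)$, sufficiently
large $L$ and $p\le\pc$, there is a $C\in(0,\infty)$ with
\begin{equation}\label{limit}
\lim_{n\to\infty}\frac{Z_p(k_n;n)}{Z_p(0;n)}=e^{-C|k|^{\alpha\wedge2}}
\qquad(k\in\mR^d).
\end{equation}
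The gyration radius was later determined under the same restrictions on $d$ and $L$
\cite{CS3}. These results, like their finite-variance predecessors \cite{HS,NY}, use
the lace expansion, which needs a small parameter to converge.

Our first result needs no small parameter.

\begin{theorem}\label{thm1}
Let $\alpha>0$ and let $L$ be arbitrary. Suppose either that $p<\pc$ and $d\ge1$, or
that $p=\pc$ and $d>2\alpha$. Then $m_p^nZ_p(0;n)$ has a limit $A_\infty\in[1,\infty)$,
and \eqref{limit} holds for some $C\in(0,\infty)$. If $\alpha\le2$, then
$C=pm_pA_\infty$. In the critical case, $m_{\pc}=1$.
\end{theorem}

Our second result shows that, for $\alpha<2$, the condition $d>2\alpha$ cannot be
weakened to $d\ge2\alpha$, and it identifies what replaces \eqref{limit}.

\begin{theorem}\label{thm2}
Let $d=2\alpha\in\{1,2,3\}$ and $L\gg1$. There is an $A_*\in(0,\infty)$ such that, for
every $k\in\mR^d$,
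\[
Z_{\pc}(0;n)\sim A_*(\log n)^{1/7},\qquad
\lim_{n\to\infty}\frac{Z_{\pc}\big(k_n(\log n)^{-1/(7\alpha)};n\big)}{Z_{\pc}(0;n)}
=e^{-\pc A_*|k|^\alpha}.
\]
\end{theorem}

The exponent $1/7$ agrees with the non-rigorous field theory of Janssen, Oerding, van
Wijland and Hilhorst \cite{JOWH} and of Janssen and Stenull \cite[(3.29)]{JS}. We know
of no earlier rigorous determination of a nonzero logarithmic exponent for
$Z_{\pc}(0;n)$ in an oriented percolation model.

The closest work in method is that of Hutchcroft \cite{H1,H3}, who treated
\emph{unoriented} long-range percolation for $d>3\alpha$ and for $d=3\alpha<6$ with no
small parameter. We take three ideas from it: differentiating with respect to a cut-off
on the bond length, running a bootstrap downwards from infinite cut-off, and finding
logarithms from second-order terms in the resulting equations. The usual triangle bound
on the error in these equations would again lead to the condition $d>3\alpha$. We reach
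$d>2\alpha$ by conditioning on one occupied path, which has just one vertex at each
time. This bounds the error pointwise by a multiple of the two-point function itself
(Lemma~\ref{lem:ode}), and so it also gives control at a single time $n$. For the
subcritical contact process with general infection rates, a related convergence theorem
for the process seen from a typical site is due to Sturm and Swart \cite{SS}.

Some cases remain open. At $p=\pc$ we do not remove the spread-out assumption when
$\alpha>2$ and $4<d\le2\alpha$, nor in Theorem~\ref{thm2}. We also do not treat the
critical point for $d=4$ and $\alpha\ge2$.

Section~\ref{s2} introduces the truncated model and its basic estimates. In
Section~\ref{s3} we deduce both theorems from two key propositions, which are proved in
Sections~\ref{s4} and~\ref{s5}. Section~\ref{s5} is needed only for Theorem~\ref{thm2}.
We use Russo's formula and the Harris and BK inequalities freely; see \cite{G}.

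\section{The truncated model}\label{s2}

Bold letters denote points $\xv=(x,t_{\xv})$ of $\mZ^{d+1}$, and $*$ denotes
convolution. We write $\hat f(k,z)=\sum_{x,n}f(x,n)e^{ik\cdot x}z^n$ and
$\hat f(k)=\hat f(k,1)$ for $k\in[-\pi,\pi]^d$.

\subsection{The differential equation}

Fix a $C^1$ function $\phi$ that equals $1$ on $[0,1]$, vanishes on $[2,\infty)$, and
has $\phi'<0$ on $(1,2)$. The truncated model has bond probabilities $pD_r(x)$, where
$D_r(x)=D(x)\phi(|x|/r)$. Given $m\ge1$, we define $s$ for large $r$ by
\[
e^{-s}=m\sum_{|x|>r}\log\frac{1-pD_r(x)}{1-pD(x)}.
\]
By \eqref{tail}, the right-hand side and its derivative with respect to $-\log r$ are
both comparable to $pmL^\alpha r^{-\alpha}$. We may therefore use $s\ge s_0$ as the
parameter, where $s_0$ is large and fixed. A dot means $\partial_s$, and the subscript
$s$ is often omitted. Let
\[
j_s(x,n)=-m\,\delta_{n,1}\,\partial_s\log\big(1-pD_r(x)\big)\qquad(r<|x|<2r),
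\]
and let $j_s=0$ elsewhere. Then
\begin{equation}\label{j}
\begin{gathered}
\|j\|_1=e^{-s}\asymp pmL^\alpha r^{-\alpha},\qquad\|j\|_\infty\asymp e^{-s}r^{-d},\\
|\hat j(k)|\le(1-c)e^{-s}\quad\text{if }r|k|\ge1.
\end{gathered}
\end{equation}
The last bound holds because $j\asymp\|j\|_\infty$ on a cube of side comparable to $r$.
The constants in \eqref{j} do not depend on $p,m,L$.

Let $\omega$ be the set of occupied bonds. For an event $\mathcal E$ depending on
finitely many bonds, Russo's formula gives
\begin{equation}\label{russo}
\partial_s\mP(\mathcal E)\le\frac1m\sum_{e=(\uv,\wv)}j(\wv-\uv)\,
\mP(\omega\notin\mathcal E,\ \omega\cup e\in\mathcal E),
\end{equation}
with equality if $\mathcal E$ is increasing. We also use the Harris inequality in the
following form. If $W$ is a finite set of bonds, $\mathcal D$ is decreasing, and
$\mathcal E$ is increasing and does not depend on the bonds of $W$, then
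\begin{equation}\label{harris}
\mP(\mathcal E\mid W\subset\omega,\ \mathcal D)\le\mP(\mathcal E).
\end{equation}
Conditioning on $W$ being the first fully occupied member of an ordered list is of this
type.

Let $\tau_s(\xv)=\mP(\ov\to\xv)$ in the truncated model, and put
\[
G_s(x,n)=\tau_s(x,n)m^n,\quad g_s(n)=\sum_xG_s(x,n),\quad X_s=\|G_s\|_1,\quad
\beta_s=\|j_s\|_\infty\|\tau_s\|_1^2.
\]
Splitting a path at each of its $n+1$ vertices gives
\begin{equation}\label{submult}
(n+1)G(x,n)\le(G*G)(x,n).
\end{equation}
Similarly, $g$ is submultiplicative. So $g$ decays exponentially whenever $X<\infty$,
which justifies differentiating the sums below term by term.

\begin{lemma}\label{lem:ode}
We have $\dot G=G*j*G-E$, where $0\le E(x,n)\le\beta\,n\,G(x,n)$.
\end{lemma}

\begin{proof}
Let $\xv=(x,n)$. For a bond $(\uv,\wv)$, the events $\ov\to\uv$ and $\wv\to\xv$ are
independent. Hence \eqref{russo} gives the equation, with
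\begin{equation}\label{E}
E(\xv)=m^{n-1}\sum_{\uv,\wv}j(\wv-\uv)\,\mP(\ov\to\uv,\ \wv\to\xv,\ \ov\to\xv).
\end{equation}
Order the paths from $\ov$ to $\xv$, and condition on the first occupied one being
$(\gamma_0,\dots,\gamma_n)$. If $\ov\to\uv$ and $\wv\to\xv$, then $\gamma_i\to\uv$ and
$\wv\to\gamma_{i'}$ without using bonds of $\gamma$, for some $i\le t_{\uv}<i'$. These
two connections lie in disjoint time intervals. By \eqref{harris}, the conditional
probability is at most $\sum_{i,i'}\tau(\uv-\gamma_i)\tau(\gamma_{i'}-\wv)$. Bound $j$
by $\|j\|_\infty$. For each of the $n$ values of $t_{\uv}$, the sum over $i,i',u,w$ is
at most $\|\tau\|_1^2$.
\end{proof}

\subsection{Susceptibility and moments}

From now on, $m=m_p$ if $p<\pc$ and $m=1$ if $p=\pc$. In both cases $X_s\uparrow\infty$.
We call the setting of Theorem~\ref{thm1} \emph{Case I}, and that of Theorem~\ref{thm2}
\emph{Case II}. In Case II we put $\lambda=(\pc L^\alpha)^{-2}\le L^{-d}$, so that
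$r^{-d}e^{2s}\asymp\lambda$.

We write $u\lesssim v$ or $u=O(v)$ if $|u|\le Cv$ for all large $s$. \emph{In Case II
the constant $C$ is independent of $L$}, though the threshold for $s$ may depend on $L$.
The exponent $\delta>0$ depends only on $d$ and $\alpha$, and may decrease from line to
line.

A function of $s$ is \emph{negligible} if it tends to zero (Case I) or is $O(\lambda)$
(Case II). A positive function $v$ has \emph{rate} $\gamma$ if $v_se^{-\gamma s}$ is
comparable to a function with negligible logarithmic derivative. For locally Lipschitz
$u\ge0$, Gronwall's inequality shows that
\begin{equation}\label{gronwall}
\dot u\le(\kappa+\text{negligible})\,u+O(v),\quad v\text{ has rate }\gamma>\kappa
\quad\Longrightarrow\quad u\lesssim v.
\end{equation}
The initial value of $u$ contributes only $o(v)$, so it does not affect the constant.

\begin{lemma}\label{lem:X}
For all large $s$, we have $e^s\le X_s\le2e^s$.
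\end{lemma}

\begin{proof}
By Lemma~\ref{lem:ode} and \eqref{submult}, whenever $X$ is finite,
\begin{equation}\label{Xinv}
\partial_sX^{-1}=-e^{-s}+X^{-2}\|E\|_1,\qquad0\le X^{-2}\|E\|_1\le\beta.
\end{equation}
First replace $(p,m)$ by $(p,m')$ with $1\le m'<m$ if $p<\pc$, and by $(p',1)$ with
$\pc/2\le p'<\pc$ if $p=\pc$. Then $X_t$ is bounded, so $X_t\le2e^t$ for all large $t$.
Whenever $X_t\le2e^t$ and $r_t\ge r_0$, \eqref{j} gives
\begin{equation}\label{beta}
\beta_t\le Ce^{-t}r_t^{-d}\min\{\chi_p,2e^t\}^2\le e^{-t}/4,
\end{equation}
where $r_0$ is independent of $m'$ and $p'$. The second inequality uses
$\chi_p<\infty$, or $d>2\alpha$, or the smallness of $\lambda$.

If $r_s\ge r_0$ and $X_t\le2e^t$ for all $t\ge s$, then integrating \eqref{Xinv} over
$[s,\infty)$ gives the stronger bound $X_s\le\frac43e^s$. By continuity, this bound
holds whenever $r_s\ge r_0$. Letting $m'\uparrow m$ or $p'\uparrow\pc$ at fixed $r$
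proves the upper bound. The lower bound follows from \eqref{Xinv} and
$X_s\uparrow\infty$.
\end{proof}

We define a time scale $T$, an amplitude $A$, a variance $\sigma$ and a length scale
$\ell$ by
\begin{gather*}
T=\frac1X\sum_n(n+1)g(n),\qquad A=\frac XT,\qquad
\sigma=\frac1{X^2}\sum_{x,n}x_1^2G(x,n),\\
\ell=\begin{cases}r&(\alpha<2),\\ \sqrt{\sigma X}&(\alpha\ge2).\end{cases}
\end{gather*}
By \eqref{submult}, $A\ge1$. Errors are measured by
\[
\eta=s^{-2}\quad\text{(Case I)},\qquad\eta=\lambda/A\quad\text{(Case II)}.
\]

\begin{lemma}\label{lem:mom}
We have
\begin{gather}
\beta T\lesssim\eta,\qquad Xe^{-s}=1+O(\eta),\qquad\dot A/A=O(\eta),\label{slow}\\
\sum_n(n+1)^2g(n)\lesssim XT^2,\qquad\sum_{x,n}|x|^4G(x,n)\lesssim X\ell^4.\label{mom}
\end{gather}
In Case I, $A_s\to A_\infty\in[1,\infty)$. If $\alpha>2$, then
$\sigma_s\to\sigma_\infty\in(0,\infty)$. If $\alpha=2$, then $\sigma_s\sim2pmv_2\log r$.
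The rates of $X,T,\ell,\eta$ are $1,1,1/(\alpha\wedge2),0$, respectively.
\end{lemma}

\begin{proof}
By the first inequality in \eqref{beta}, $\beta X$ decays exponentially in Case I. In
Case II, $\beta X\asymp\lambda$. So $Xe^{-s}-1$ is negligible, by \eqref{Xinv}. Since
$\partial_s(XT)=2e^{-s}X^2T-\sum(n+1)E$ and $A=X^2/(XT)$,
\begin{equation}\label{Adot}
\frac{\dot A}A=\frac{\sum(n+1)E}{XT}-\frac{2\|E\|_1}X.
\end{equation}
By Lemma~\ref{lem:ode} and \eqref{submult}, each term on the right is at most
$2\beta X$. Thus $A$ and $\eta$ have rate $0$, $T$ has rate $1$, $\beta T\lesssim\eta$,
and $A$ converges in Case I.

The sum $u=\sum(n+1)^2g$ obeys $\dot u\le2Xe^{-s}u+2e^{-s}(XT)^2$, so
\eqref{gronwall} gives $u\lesssim XT^2$. Inserting $E\lesssim\eta(n/T)G$ into
\eqref{Xinv} and \eqref{Adot} now proves \eqref{slow}.

By spatial symmetry and \eqref{submult}, we have $\sum x_1^2E\le2\beta X\sum x_1^2G$.
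Therefore
\begin{equation}\label{sigma}
\Big|\dot\sigma-\sum x_1^2j\Big|\le2\beta X\sigma,\qquad\sum x_1^2j\asymp e^{-s}r^2.
\end{equation}
For $\alpha<2$, this gives $\sigma\lesssim e^{-s}r^2$ by \eqref{gronwall}. For
$\alpha>2$, it gives convergence to a positive limit. For $\alpha=2$, it gives
$\sigma\sim pm\sum_{|x|\le r}x_1^2D(x)$. The last sum is asymptotic to $2v_2\log r$, by
\eqref{valpha} and the expansion
$1-\hat D(k)=\frac12|k|^2\sum_{|x|\le1/|k|}x_1^2D(x)+O(|k|^2)$.

In every case $r\lesssim\ell$, $\sigma X\lesssim\ell^2$, and $\ell$ has the stated rate.
Finally, $u=\sum x_1^4G$ obeys $\dot u\le2Xe^{-s}u+O(X\ell^4)$, because odd moments
vanish. Apply \eqref{gronwall} once more.
\end{proof}

\section{Proof of the theorems subject to two key propositions}\label{s3}

Let
\begin{gather*}
\psi_s(k)=\begin{cases}\int_{s_0}^s\big(e^{-t}-\hat j_t(k)\big)\dd t&(\alpha<2),\\
\frac12\sigma_s|k|^2&(\alpha\ge2),\end{cases}\qquad a_s(k)=e^{-s}+\psi_s(k),\\
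\Gamma_s(k,z)=\frac1{a_s(k)+(1-z)/A_s},\qquad
\varrho_s(k,\theta)=\ell_s|k|+T_s|\theta|.
\end{gather*}

\begin{proposition}\label{prp1}
In both cases, uniformly in $(k,\theta)\in[-\pi,\pi]^{d+1}$ and $|z|\le1$,
\begin{align}
|\hat G(k,z)-\Gamma(k,z)|&\lesssim\eta^\delta X,\label{close}\\
|\hat G(k,e^{i\theta})|&\lesssim(\varrho^{-\delta}+\eta)X,\label{decay}\\
\|(n+1)^lg\|_2&\lesssim XT^{l-1/2}\qquad(l=0,1,2).\label{l2}
\end{align}
\end{proposition}

\begin{proposition}\label{prp2}
In Case II, $A_s\sim A_*s^{1/7}$ for some $A_*\in(0,\infty)$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm1} and \ref{thm2} subject to the propositions]
In both cases $\eta\to0$. Fix $\Lambda\ge1$, and for large $n$ choose $s$ with
$T_s=n/\Lambda$. Then $s\sim\log n$. Let
\[
K=\int_s^\infty j_t\,\dd t,\qquad U=\sum_{i\ge0}G_s*(K*G_s)^{*i}.
\]
Define $U_t$ in the same way with $\int_s^tj$ in place of $K$, so that
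$\partial_tU_t=U_t*j_t*U_t$. By Lemma~\ref{lem:ode}, $G_t$ is a subsolution of this
equation, and $G_t(x,n)\exp(n\int_s^t\beta)$ is a supersolution. Induction on the time
variable gives
\begin{equation}\label{sandwich}
e^{-n\int_s^\infty\beta}\,U(x,n)\le m^n\mP_p\big((o,0)\to(x,n)\big)\le U(x,n).
\end{equation}
Here $n\int_s^\infty\beta\lesssim\Lambda\eta\to0$. So it suffices to study the $n$th
coefficient of
\[
\hat U(k,z)=\hat G+z\hat K\hat G^2+f(\hat G),\qquad
f(u)=\frac{(z\hat K)^2u^3}{1-z\hat Ku},\qquad\hat K=\hat K(k).
\]

By \eqref{l2}, $n\dot g(n)\le ne^{-s}(g*g)(n-1)\lesssim X$ uniformly in $n$, and hence
$ng(n)\lesssim X$. The first two terms of $\hat U$ therefore contribute $O(A/\Lambda)$.
The same holds with $\Gamma$ in place of $\hat G$, because the coefficients of $\Gamma$
are at most $A(1+1/T)^{-n}$.

On the circle $|z|=1-1/T$ we have $|\Gamma|\le X/2$. Since $|\hat K|\le e^{-s}$,
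\eqref{slow} and \eqref{close} give
\[
|f(\hat G)-f(\Gamma)|\lesssim\eta^\delta X^{-1}(|\hat G|^2+|\Gamma|^2)
\]
on that circle. By Cauchy's formula, Parseval's identity and \eqref{l2}, the $n$th
coefficient of this difference is $O(e^{2\Lambda}\eta^\delta A)$. Expanding
$\Gamma/(1-z\hat K\Gamma)$ in powers of $z$, and using \eqref{sandwich}, we obtain
\begin{equation}\label{coef}
\frac{m^nZ_p(k;n)}{A}=\frac1{1+Aa}\Big(1-\frac{A(a-\hat K)}{1+Aa}\Big)^n
+O(\Lambda^{-1})+o(1),
\end{equation}
uniformly in $k$. At $k=0$ we have $a=\hat K$ and $Aa\to0$. Letting $n\to\infty$ and
then $\Lambda\to\infty$ proves the assertions about $Z_p(0;n)$ and $m_{\pc}$.

For the limit distribution, it remains to compute the limit of $nA(a-\hat K)$ at the
wave vectors in the theorems.

\smallskip
(i) Let $\alpha<2$. Then $a-\hat K=\sum_x(1-\cos k\cdot x)J(x)$, where
$J(x)=\int_{s_0}^\infty j_t(x,1)\dd t\sim pmD(x)$ as $|x|\to\infty$. Hence
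$a-\hat K\sim pmv_\alpha|k|^\alpha$ as $k\to0$. The limit is $pmA_\infty|k|^\alpha$ in
Case I and $\pc A_*|k|^\alpha$ in Case II.

\smallskip
(ii) Let $\alpha\ge2$. Now $r_s|k_n|\to0$ and $ne^{-s}=O(\Lambda)$, so
$n(e^{-s}-\hat K(k_n))\to0$. By Lemma~\ref{lem:mom}, $nA\psi_s(k_n)\to C|k|^2$. Here
$C=pmA_\infty$ if $\alpha=2$, and $C=A_\infty\sigma_\infty/(2v_\alpha)$ if $\alpha>2$.

\smallskip
These limits do not depend on $\Lambda$, and they imply $Aa\to0$. Both theorems now
follow from \eqref{coef}.
\end{proof}

\section{Proof of Proposition \ref{prp1}}\label{s4}

We compare $\hat G$ with $\Gamma$ at low frequencies in Section~\ref{s41}. In
Section~\ref{s42} we show that $\hat G$ is small at all other frequencies.

\subsection{Low frequencies}\label{s41}

\begin{lemma}\label{lem:low}
If $\varrho\le\eta^{-1/16}$, then
$|\hat G(k,e^{i\theta})-\Gamma(k,e^{i\theta})|\lesssim\eta^\delta(1+\varrho^4)X$.
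\end{lemma}

\begin{proof}
Let $s'=s-\frac12\log(1/\eta_s)$, and use primes for quantities at $s'$. By
\eqref{slow}, which in Case II gives $|\dot A|\lesssim\lambda$, we have
\begin{equation}\label{window}
\eta_t\asymp\eta,\quad\frac{A_t}A=1+O\big(\eta\log\tfrac1\eta\big)\quad(s'\le t\le s),
\qquad\frac{T'}T+\frac{\ell'^2}{\ell^2}\lesssim\eta^{1/2}.
\end{equation}
For $t\in[s',s]$, define $u_t$ by
\[
\frac1{u_t}=e^{-t}+\frac{1-e^{i\theta}}{A_s}+\frac{\sigma'|k|^2}2
+\int_{s'}^t\big(e^{-v}-\hat j_v(k)\big)\dd v.
\]
Then $|u_t|\le e^t$ and $\partial_tu_t=\hat j_t(k)u_t^2$. Also
$|\theta|\le\varrho/T\lesssim\eta$. By Taylor's theorem, symmetry, \eqref{mom} and
\eqref{window}, both $\hat G_{s'}$ and $u_{s'}$ equal
\[
X'\Big(1+i\theta T'-\tfrac12\sigma'X'|k|^2+O\big(\eta(1+\varrho^4)\big)\Big).
\]
Since $\partial_t\hat G_t=e^{i\theta}\hat j_t(k)\hat G_t^2+O(\eta e^t)$, we have
\[
|\partial_t(\hat G_t-u_t)|\le(2+O(\eta))|\hat G_t-u_t|+O(\eta e^t).
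\]
Integrating over $[s',s]$ gives $|\hat G_s-u_s|\lesssim\eta^{1/2}(1+\varrho^4)X$.

It remains to bound $|u_s-\Gamma|\le e^{2s}|u_s^{-1}-\Gamma^{-1}|$. If $\alpha<2$, then
\[
e^s|u_s^{-1}-\Gamma^{-1}|=e^s\big|\tfrac12\sigma'|k|^2-\psi_{s'}(k)\big|
\lesssim e^{s-s'}r'^2|k|^2\lesssim\eta^{1/\alpha-1/2}\varrho^2.
\]
If $\alpha\ge2$, then $s-s'=\log s$. By \eqref{sigma} and Lemma~\ref{lem:mom}, the same
quantity is $O(\varrho^2s^{-1}\log s)=O(\eta^{1/4}\varrho^2)$.
\end{proof}

\subsection{High frequencies}\label{s42}

\begin{proof}[Proof of Proposition \ref{prp1}]
For $\alpha<2$, the last bound in \eqref{j} gives
\begin{equation}\label{psilow}
1+e^s\psi_s(k)\gtrsim\min\{(r|k|)^\alpha,e^{s-s_0}\}.
\end{equation}
Thus, for every $\alpha$,
\begin{equation}\label{Gdecay}
|\Gamma(k,e^{i\theta})|\lesssim\frac X{1+e^s\psi_s(k)+T|\theta|}
\lesssim(\varrho^{-\delta}+\eta)X.
\end{equation}
Put $\xi=(k,\theta)$ and $w_s(\xi)=|\hat G_s(k,e^{i\theta})|/X_s\le1$. By
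Lemma~\ref{lem:ode},
\begin{equation}\label{w}
\dot w\le Xe^{-s}\big(e^s|\hat j(k)|w^2-w\big)+O(\eta).
\end{equation}
Hence there is an $s_1$ with the following property. If $w_t(\xi)\le1/2$ for some
$t\ge s_1$, then this bound persists, and
\begin{equation}\label{persist}
w_s(\xi)\lesssim e^{-(s-t)/2}+\eta_s\qquad(s\ge t).
\end{equation}

By Lemma~\ref{lem:low} and \eqref{Gdecay}, we can choose a constant $R$, and enlarge
$s_1$, so that $w_t(\xi)\le1/2$ whenever $t\ge s_1$ and $\varrho_t(\xi)=R$. Suppose that
$\varrho_{s_1}(\xi)\le R\le\varrho_s(\xi)$, and choose $t\in[s_1,s]$ with
$\varrho_t(\xi)=R$. Since $\varrho_s\lesssim e^{C(s-t)}R$, \eqref{persist} gives
\eqref{decay}. If $\varrho_s\le R$, then \eqref{decay} is trivial.

The remaining frequencies lie in the compact set $\{\varrho_{s_1}\ge R\}$, which does
not contain $0$. We claim that each $\xi\ne0$ has $w_t(\xi)<1/2$ for some $t\ge s_1$.
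By compactness and persistence, a single $t$ then works for the whole set. Thus
$w_s\lesssim\eta_s$ there by \eqref{persist}, and \eqref{decay} follows.

If $k\ne0$, then \eqref{j} and \eqref{w} give $\dot w\le-cw+O(\eta)$ for large $s$,
which proves the claim. Let $k=0$ and $\theta\ne0$. If $g(n)<1/2$, then
submultiplicativity gives
\[
XT\le\sum_{i\ge0}(i+1)n\,2^{-i}X=4nX.
\]
So $g(n)\ge1/2$ for all $n<T/4$. Subtracting $1/2$ from these terms gives
\[
|\hat G(0,e^{i\theta})|\le X-T/8+|1-e^{i\theta}|^{-1}.
\]
Thus $1-w\ge1/(9A)$ for large $s$. Since $\eta A$ is negligible, \eqref{w} yields
$\partial_s(1-w)\ge(1-w)/4$ as long as $w\ge1/2$. This cannot continue forever, which
proves the claim.

To obtain \eqref{close} for $|z|=1$, use Lemma~\ref{lem:low} when $\varrho$ is less than
a sufficiently small power of $1/\eta$, and use \eqref{decay} and \eqref{Gdecay}
otherwise. The maximum principle extends the bound to $|z|\le1$.

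Finally, we prove \eqref{l2}. Split Parseval's integral at $T|\theta|=R'$, where $R'$ is
a large constant. By \eqref{decay},
\[
\partial_s\|g\|_2\le e^{-s}\|g*g\|_2\le\tfrac14\|g\|_2+O(XT^{-1/2}).
\]
So \eqref{gronwall} gives the case $l=0$. For $l=1,2$, we have
\[
\partial_s\|(n+1)^lg\|_2\le e^{-s}\sum_{i=0}^l\binom li
\big\|((n+1)^ig)*((n+1)^{l-i}g)\big\|_2.
\]
Apply Young's inequality with the higher power in $\ell^1$. By \eqref{mom} and induction
on $l$, the right-hand side is $O(XT^{l-1/2})$. Now integrate.
\end{proof}

\section{Proof of Proposition \ref{prp2}}\label{s5}

Throughout this section we are in Case II, so $G=\tau$ and
$\|j\|_\infty X^3\asymp\lambda$. We follow $A$ together with the vertex factor
\[
V=X^{-3}\sum_{\bv,\cv}\mP(\ov\to\bv,\ \ov\to\cv).
\]
In Section~\ref{s51} we express their derivatives through four- and five-point
functions, and bound these functions. In Section~\ref{s52} we approximate them by tree
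diagrams with a factor $V$ at each inner vertex. In Section~\ref{s53} we evaluate the
resulting loops.

\subsection{Diagrammatic bounds on the higher-point functions}\label{s51}

For a collection $B$ of at most two points, write $\av\to B$ if $\av$ is connected to
each of them. Define
\begin{align*}
H_B&=\mP(\av\to B)\,G(\cv-\yv)-\mP(\av\to B,\ \yv\to\cv,\ \av\not\to\cv),\\
H'&=\mP\big(\av\to\xv,\ \yv\to\bv,\ \yv\to\cv,\ \{\av\to\bv\}\cup\{\av\to\cv\}\big).
\end{align*}
All functions of several points are translation invariant, and \emph{sums over all their
arguments are taken modulo translation}. Let $\bar n$ be one plus the largest time
difference between the arguments, and put $\langle F\rangle=\sum j(\yv-\xv)F$.

When $t_{\xv}<t_{\yv}$, we have $H_{\xv}=\mP(\av\to\xv,\yv\to\cv,\av\to\cv)$. So
\eqref{E} gives $\|E\|_1=\langle H_{\xv}\rangle$ and
$\sum(n+1)E=\langle\bar nH_{\xv}\rangle$.

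Next apply \eqref{russo} to $\{\av\to\bv,\av\to\cv\}$. A new bond $(\xv,\yv)$ creates
the connection to $\cv$ only, to $\bv$ only, or to both. Therefore
$\partial_s(VX^3)=3e^{-s}VX^4-2\langle H_{\xv,\bv}\rangle-\langle H'\rangle$. Together
with \eqref{Adot}, this gives the exact equations
\begin{equation}\label{exact}
\frac{\dot A}A=\frac{\langle\bar nH_{\xv}\rangle}{XT}-\frac{2\langle H_{\xv}\rangle}X,
\qquad
\frac{\dot V}V=\frac{3\langle H_{\xv}\rangle}X
-\frac{2\langle H_{\xv,\bv}\rangle+\langle H'\rangle}{VX^3}.
\end{equation}

A \emph{shape} $S$ is an oriented tree with $N\in\{2,\dots,5\}$ labelled leaves, in which
every inner vertex has degree three and has both an incoming and an outgoing edge. Each
leaf is a \emph{source} or a \emph{sink}. Given positions for the leaves, an
\emph{embedding} maps the inner vertices to points and the edges to bond-disjoint
oriented paths, possibly of length zero. We define three functions of the leaf positions.
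\begin{itemize}
\item $F_S$ is the probability that $S$ has an occupied embedding.
\item $F_*$ is the probability that some shape with the given sources and sinks has one.
\item $\Delta_S$ is the tree diagram: the product of $G$ over the edges of $S$, summed
over the positions of the inner vertices.
\end{itemize}
The BK inequality gives the tree-graph bound $F_S\le\Delta_S$, as in \cite{AN}. For
$N=3$ the sources and sinks determine the shape, and $\sum F_S=VX^3$ for both types, by
time reversal.

Cutting an edge $f$ of $S$ produces a shape $S_f^-$ with a new sink $\uv$ and a shape
$S_f^+$ with a new source $\wv$. For functions $F^\pm$ of their leaves, we write
\[
F^-\bowtie F^+=\sum_{\uv,\wv}F^-(\dots,\uv)\,j(\wv-\uv)\,F^+(\wv,\dots).
\]
Put $\Phi_S=F_S$ for $N\le3$. For $N=4,5$, define $\Phi_S$ by the linear equations
\begin{equation}\label{Phi}
\dot\Phi_S=\sum_f\Phi_{S_f^-}\bowtie\Phi_{S_f^+},\qquad\Phi_S=\Delta_S\ \text{ at }s=s_0.
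\end{equation}
These equations are triangular. Indeed, each function on the right either has fewer
leaves, or has a smaller sum of the (nonnegative) time differences between the sources
and sinks joined by an oriented path of $S$. So a family of nonnegative functions
obeying \eqref{Phi} with $\le$ in place of $=$ is bounded by $\Phi$, by induction.

We need two families of shapes.
\begin{itemize}
\item A shape in $\cA_B$ consists of a tree directed from $\av$ to $B\cup\{\vv\}$,
together with edges $\yv\to\vv\to\cv$. Thus $\cA_\emptyset$ and $\cA_{\xv}$ have one
member each, and $\cA_{\xv,\bv}$ has three.
\item A shape in $\cA'$ is obtained from the fork directed from $\yv$ to $\{\bv,\cv\}$ by
placing a vertex $\vv$ on one of its three edges, and adding a fork directed from $\av$
to $\{\xv,\vv\}$.
\end{itemize}

\begin{lemma}\label{lem:upper}
We have $F_S\le\Phi_S$. Let $R_*=\sum_S\Phi_S-F_*\ge0$, where the sum is over all shapes
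with the given sources and sinks. Then
\[
0\le\sum_{S\in\cA_B}\Phi_S-H_B\le R_*,\qquad0\le\sum_{S\in\cA'}\Phi_S-H'\le R_*,
\]
where $t_{\xv}<t_{\yv}$ is assumed in the second statement.
\end{lemma}

\begin{proof}
A bond that creates an embedding cuts it into two bond-disjoint embeddings. By
\eqref{russo} and BK,
\begin{equation}\label{Fupper}
\dot F_S\le\sum_fF_{S_f^-}\bowtie F_{S_f^+},
\end{equation}
and so $F_S\le\Phi_S$. By the union bound, the probability that some shape in a family
$\cA$ has an occupied embedding therefore lies between $\sum_{\cA}\Phi_S-R_*$ and
$\sum_{\cA}\Phi_S$.

For $\cA'$ this probability is $H'$. To see this, take an occupied fork from $\yv$, and
follow a path from $\av$ until it first meets the fork. The branch to $\xv$ ends before
time $t_{\yv}$, so it misses the fork.

The disjoint occurrence of $\av\to B$ and $\yv\to\cv$ contains two incompatible events.
One is $\{\av\to B,\yv\to\cv,\av\not\to\cv\}$. The other is that a shape in $\cA_B$ has
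an occupied embedding. So BK gives the lower bound on $H_B$.

For the upper bound, let $\omega,\omega'$ be independent configurations, and let
$\Omega\subset\mZ^{d+1}$. Let $\cC$ be the set reached from $\av$ within $\Omega$ in
$\omega$. Define $H_B^\Omega$ as the probability that $B\subset\cC$ and that, in
$\omega'$, $\yv\to\cv$ within $\Omega$ but not within $\Omega\setminus\cC$. Conditioning
on $\cC$ shows that $H_B=H_B^{\mZ^{d+1}}$, and that
$H_\emptyset^\Omega\le\mP(\av\to\cv,\yv\to\cv)$. Also
\[
H_B^\Omega\le\sum_{\vv}\mP(\av\to B\cup\{\vv\})G(\vv-\yv)G(\cv-\vv)
\le\sum_{S\in\cA_B}\Delta_S.
\]
Now apply \eqref{russo} to $H^\Omega_B$. A new bond $(\uv,\wv)$ can create the event in
three ways.

\smallskip
(a) The bond is added to $\omega'$. Then $\yv\to\uv$ and $\wv\to\cv$ within $\Omega$, and
one of these fails within $\Omega\setminus\cC$. The probability is at most
$H_B^\Omega|_{\cv=\uv}\,G(\cv-\wv)+G(\uv-\yv)\,H_B^\Omega|_{\yv=\wv}$.

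\smallskip
(b) The bond is added to $\omega$, and $\yv\to\cv$ held within $\Omega\setminus\cC$ for
the old $\cC$. Put $B'=B\setminus\cC$. Given $\cC$, the bonds within
$\Omega\setminus\cC$ are unexplored. So for each value of $B'$ the probability is at most
\[
\mP\big(\av\to(B\setminus B')\cup\{\uv\}\big)\,\sup_{\Omega'}H_{B'}^{\Omega'}|_{\av=\wv}.
\]

(c) The bond is added to $\omega$, and that connection already failed. Then
$B'=B\setminus\cC$ is nonempty, and for each value of $B'$ the probability is at most
$H^\Omega_{(B\setminus B')\cup\{\uv\}}\,\mP(\wv\to B')$.

\smallskip
Each one-source probability here is at most the sum of $\Phi_S$ over the one-source
shapes with those leaves. The three cases then match the terms of \eqref{Phi}, summed
over $\cA_B$. Case (a) corresponds to the edges at $\yv$ and $\cv$, case (b) to the edges
between $\av$ and $\vv$, and case (c) to the other edges. The triangular induction,
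carried out for all $\Omega$ at once, gives $H_B^\Omega\le\sum_{\cA_B}\Phi_S$.
\end{proof}

To control $R_*$ we need a lower bound on $\dot F_*$. A \emph{split} is an ordered
partition of the leaves into a $-$ part containing a source and a $+$ part containing a
sink. We add a sink $\uv$ to the first part and a source $\wv$ to the second, and denote
the corresponding quantities by $F_*^\pm$ and $\bar n^\pm$.

For a function $F$ and a pair of distinct leaves, sum $|F|$ over all positions in which
the time difference of that pair is $t$. For $q\in\{1,2,\infty\}$, let $[F]_q$ be the
$\ell^q$ norm of this function of $t$, maximized over the pairs. In particular,
\begin{equation}\label{bracket}
[F]_1=\sum|F|,\qquad|\langle F\rangle|\le\|j\|_\infty[F]_\infty.
\end{equation}

\begin{lemma}\label{lem:lower}
We have $\dot F_*\ge\sum_{\rm splits}F_*^-\bowtie F_*^+-E_*$, where $E_*\ge0$ and
\[
[E_*]_q\lesssim\frac\eta T\sum_{\rm splits}
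\min\Big\{\big[(\bar nF_*^-)\bowtie F_*^+\big]_q,\
\big[F_*^-\bowtie(\bar nF_*^+)\big]_q\Big\}.
\]
\end{lemma}

\begin{proof}
Fix $e=(\uv,\wv)$. Call a split \emph{good} if both parts have occupied embeddings and no
source of either part is connected to a sink of the other. Form a graph on the leaves,
$\uv$ and $\wv$ by joining each source to the sinks it reaches. For a good split, the two
parts are exactly the components of this graph. So at most one split is good. In that
event the two embeddings are vertex-disjoint, and $\omega\cup e$ has an embedding with
all the original leaves, while $\omega$ has none. By \eqref{russo}, it suffices to bound
$\mP(\text{good})$ from below.

Order the embeddings in a translation-invariant way. In independent configurations
$\omega^\pm$, let $W^\pm$ be the first occupied embeddings for the two parts, when they
exist. Let $\cC$ be the set reached from the $-$ sources in $\omega^-$. Let $\omega$
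agree with $\omega^-$ on the bonds starting in $\cC$, and with $\omega^+$ elsewhere. Then
$\omega$ has the percolation law. If $\cC$ misses $W^+$, then $W^\pm$ are also the first
occupied embeddings in $\omega$, and no $-$ source reaches a $+$ sink in $\omega$.

Write $G(W,W')=\sum_{\vv\in W,\,\vv'\in W'}G(\vv'-\vv)$, a sum over vertices. We apply
\eqref{harris} twice. First, given $W^\pm$, the set $\cC$ meets $W^+$ with probability at
most $G(W^-,W^+)$. Second, condition $\omega$ on its first embeddings $\tilde W^\pm$ and
on the decreasing event that no $-$ source reaches a $+$ sink. A path from a $+$ source
to a $-$ sink contains a path from $\tilde W^+$ to $\tilde W^-$ that uses no bond of
either. So the split is good with conditional probability at least
$(1-G(\tilde W^+,\tilde W^-))_+$. Together these give
\[
\mP(\text{good})\ge F_*^-F_*^+
-\mathbb E\big[G(W^-,W^+)+G(W^+,W^-);\ W^\pm\text{ exist}\big].
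\]
Let $E_*$ be the last expectation, multiplied by $j(\wv-\uv)$ and summed over $e$ and the
splits.

Fix all times, and fix the relative positions within each part. Bound $j$ by
$\|j\|_\infty$, and sum over the spatial translations of the $+$ part. An embedding has
at most seven vertices at each time, so the sum of $G(W^-,W^+)+G(W^+,W^-)$ is
$O(X\min\{\bar n^-,\bar n^+\})$. The corresponding sum in $F_*^-\bowtie F_*^+$ gives the
factor $\|j\|_1$. Since $\|j\|_\infty X/\|j\|_1\asymp\beta\lesssim\eta/T$, the lemma
follows.
\end{proof}

For $N=3$, each split has one factor $G$, and we put the weight $\bar n$ on it. This
gives $[E_*]_1\lesssim\eta VX^3$. With \eqref{Fupper} and
$\dot X/X=Xe^{-s}+O(\eta)$, we conclude that
\begin{equation}\label{Vslow}
\dot V/V=O(\eta).
\end{equation}

\subsection{Approximation by tree diagrams}\label{s52}

The natural size of an $N$-point function in the norm $[\,\cdot\,]_q$ is
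\[
\nu_{N,q}=V^{N-2}X^{2N-3}T^{1/q-1},
\]
which has rate $2N-4+1/q$. By \eqref{mom} and \eqref{l2},
$[\bar n^lG]_q\lesssim T^l\nu_{2,q}$ for $l\le2$ and $q\le2$. If $N\ge3$, any two leaves
are separated by at least two edges, so Young's inequality gives
\begin{equation}\label{Deltabd}
[\bar n^lV^{N-2}\Delta_S]_q\lesssim T^l\nu_{N,q}\qquad(l\le2,\ q=1,2,\infty).
\end{equation}
Under gluing we have $\bar n\le\bar n^-+\bar n^+$, and
\begin{equation}\label{young}
[F^-\bowtie F^+]_q\le e^{-s}\max\big\{[F^-]_q[F^+]_1,\ [F^-]_1[F^+]_q\big\}.
\end{equation}
Note that $e^{-s}\nu_{N^-,q}\,\nu_{N^+,1}\asymp\nu_{N,q}$ when $N^-+N^+=N+2$.

For a function $R$ of $N$ leaves, let $\cL R$ be the sum of the $N$ functions obtained by
gluing $G$ to one leaf. These are the terms of \eqref{Phi} in which $f$ ends at a leaf.

\begin{lemma}\label{lem:stab}
Let $N\ge3$, $\epsilon\in[0,1]$ and $l_0\le2$. Suppose that $R\ge0$ has finite norms and
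satisfies $\dot R\le\cL R+Y$, where
\[
[\bar n^lY]_q\lesssim\eta^\epsilon T^l\nu_{N,q}\qquad(l\le l_0,\ q=1,2,\infty).
\]
If $N=3$, suppose also that $[R]_1\lesssim\eta^\epsilon\nu_{3,1}$. Then $R$ obeys the
same bounds as $Y$.
\end{lemma}

\begin{proof}
We use induction on $l$, and for each $l$ we treat $q=1,2,\infty$ in turn. Fix the pair
of leaves in the definition of $u=[\bar n^lR]_q$, and expand $(\bar n^-+\bar n^+)^l$ in
each term of $\cL R$. Terms with a lower power of $\bar n$ on $R$ are already controlled.

Suppose that $q>1$ and that $G$ is glued at one of the two chosen leaves. Then we put $G$
in $\ell^2$, and we put $R$ in $\ell^1$ if $q=2$ and in $\ell^2$ if $q=\infty$. So these
terms are also already controlled. Each remaining term is at most $Xe^{-s}u$. Hence
\[
\dot u\le\kappa Xe^{-s}u+O(\eta^\epsilon T^l\nu_{N,q}),
\]
where $\kappa=N$ if $q=1$ and $\kappa=N-2$ otherwise. The rate $2N-4+l+1/q$ exceeds
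$\kappa$ unless $(N,l,q)=(3,0,1)$. So \eqref{gronwall} applies in every other case.
\end{proof}

To handle the exceptional case we need a regularity estimate. Put
$\nabla_{\zv}f=f(\cdot+\zv)-f$ and $|\zv|_s=|z|/r+|t_{\zv}|/T$.

\begin{lemma}\label{lem:reg}
Uniformly in $\zv$, we have $\|\nabla_{\zv}G\|_1\lesssim(|\zv|_s^\delta+\eta^\delta)X$.
\end{lemma}

\begin{proof}
Let $f=\nabla_{\zv}(G*j*G)$, and first suppose that $|\zv|_s\le1$. By \eqref{decay}, the
Fourier transform of $\nabla_{\zv}G$ is $O((|\zv|_s^\delta+\eta)X)$. Moreover,
$\|j*G\|_2\le\|j\|_2\|g\|_2\lesssim(r^dT)^{-1/2}$. Use the Schwarz inequality on
$\{|\yv|_s\le M\}$, and use \eqref{mom} outside this set. For $M\ge2$, this gives
\[
\|f\|_1\lesssim\big(M^{(d+1)/2}(|\zv|_s^\delta+\eta)+M^{-1}\big)X.
\]
Optimizing over $M$ and decreasing $\delta$, we get
$\|f\|_1\lesssim(|\zv|_s^\delta+\eta^\delta)X$. This bound is trivial for $|\zv|_s>1$.
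Now integrate $\|\nabla_{\zv}\dot G\|_1\le\|f\|_1+O(\eta X)$, taking $\delta$ so small
that $Xr^{-\delta}$ and $XT^{-\delta}$ have positive rates.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $R_S=\Phi_S-V^{N-2}\Delta_S$. For $3\le N\le5$, $l\le1$ and $q=1,2,\infty$,
\[
[\bar n^lR_S]_q+[\bar n^lR_*]_q\lesssim\eta^\delta T^l\nu_{N,q}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:stab} with $\epsilon=0$ to \eqref{Fupper} and \eqref{Phi}. With
\eqref{young} and induction on $N$, it shows that $\Phi_S$ obeys the bounds in
\eqref{Deltabd}. By the Schwarz inequality, it therefore suffices to treat $l=0$.

By Lemma~\ref{lem:ode} and \eqref{Vslow}, the functions $V^{N-2}\Delta_S$ solve the
differential equations in \eqref{Phi} up to a pointwise error
$O(\eta(1+\bar n/T))V^{N-2}\Delta_S$. For $N=3$, so does $\Phi_S$, up to an error at most
$E_*$. Both errors have norm $O(\eta\nu_{N,q})$. Here the glued terms in the bound on
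$E_*$ are estimated as in the proof of Lemma~\ref{lem:stab}.

\smallskip
\emph{The case $N=3$.} Here $R_*=0$, $\sum R_S=0$, and $\dot R_S=\cL R_S+Y$ with
$[Y]_q\lesssim\eta\nu_{3,q}$. Let $s'$ be as in \eqref{window}. Let $Q_t$ be the
probability distribution on $\mZ^{d+1}$ that solves
\[
\partial_tQ_t=G_t*j_t*Q_t-X_te^{-t}Q_t,\qquad Q_{s'}=\delta_{\ov}.
\]
By Lemma~\ref{lem:reg},
\begin{equation}\label{Q}
\|\nabla_{\zv}Q_s\|_1\le2e^{s'-s}+e^{-s}\int_{s'}^s\|\nabla_{\zv}G_t\|_1\,\dd t
\lesssim|\zv|_s^\delta+\eta^\delta.
\end{equation}
The evolution generated by $\cL$ on $[s',s]$ convolves each leaf variable with $Q_s$ or
its reflection, and multiplies by $\exp(3\int_{s'}^sX_te^{-t}\dd t)$. By \eqref{slow} and
\eqref{Vslow}, this factor is comparable to $\nu_{3,1}(s)/\nu_{3,1}(s')$, and likewise on
subintervals. So $Y$ contributes $O(\eta\log(1/\eta)\nu_{3,1})$ to Duhamel's formula for
$[R_S]_1$.

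For the initial term, put the first leaf at $\ov$ and call the other two $\zv_2,\zv_3$.
Convolution in the first leaf does not increase $[\,\cdot\,]_1$. Since $R_S$ sums to zero
at $s'$, this term is at most a constant times
\[
\frac{\nu_{3,1}(s)}{\nu_{3,1}(s')}\sum_{\zv_2,\zv_3}|R_{S,s'}(\ov,\zv_2,\zv_3)|
\big(\|\nabla_{\zv_2}Q_s\|_1+\|\nabla_{\zv_3}Q_s\|_1\big).
\]
We have $\sum|\zv_i|_s|R_{S,s}|\lesssim\nu_{3,1}(s)$. The temporal part of this bound was
proved above. The spatial part for $V\Delta_S$ follows from \eqref{mom}. For $F_S$ it
follows from \eqref{gronwall}, because $u=\sum|z_i|F_S$ obeys
$\dot u\le3Xe^{-s}u+O(r\nu_{3,1})$.

We use this bound at $s'$, together with $|\zv|_s\lesssim\eta^{1/4}|\zv|_{s'}$ and
\eqref{Q}, to obtain $[R_S]_1\lesssim\eta^\delta\nu_{3,1}$. Lemma~\ref{lem:stab}, applied
to $|R_S|$, gives the other two norms.

\smallskip
\emph{The cases $N=4,5$.} Subtract the equation for $V^{N-2}\Delta_S$ from \eqref{Phi}.
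The leaf edges give $\cL R_S$. Every other edge gives products of two functions with
between $3$ and $N-1$ leaves, one of which is a difference already bounded by induction.
So \eqref{young} and Lemma~\ref{lem:stab} bound $|R_S|$.

For $R_*$, sum \eqref{Phi} over $S$. The pairs $(S,f)$ correspond bijectively to the
choices of a split and a shape for each part. Subtract the inequality of
Lemma~\ref{lem:lower}, and argue in the same way.
\end{proof}

\subsection{Evaluation of the loop diagrams}\label{s53}

Let $\cI(f,f')=\sum_{\zv}f(\zv)(j*f')(\zv)$ and $\tilde G(x,n)=nG(x,n)$. Define
\begin{gather*}
I_0=\cI(G,G*G),\qquad I=\cI(\tilde G,G*G),\qquad I'=\cI(G,\tilde G*G),\\
I_1=\cI(G*G,G*G),\qquad I_2=\cI(G,G*G*G).
\end{gather*}
Adding the times along the second argument gives $I=2I'+I_0$. Also
\begin{equation}\label{Ibd}
|\cI(f,f')|\le\|j\|_\infty[f]_2[f']_2,
\end{equation}
and in particular $I_0\lesssim\lambda/T$.

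\begin{lemma}\label{lem:loops}
There is a constant $I_\infty\asymp\lambda$ such that
\[
\frac{I_1}A=I+O(\lambda\eta^\delta),\qquad\frac{I_2}A=I'+O(\lambda\eta^\delta),\qquad
I=I_\infty\big(1+o(1)+O(\eta^\delta)\big).
\]
\end{lemma}

\begin{proof}
On the unit circle, $\partial_\theta^2(\hat G-\Gamma)=O(XT^2)$ by \eqref{mom}. We
interpolate with \eqref{close}, using
$\|f'\|_\infty^2\le4\|f\|_\infty\|f''\|_\infty$, and we note that
$-i\partial_\theta\Gamma=e^{i\theta}\Gamma^2/A$. This shows that, for some $\delta_0>0$,
\begin{equation}\label{interp}
|\hat G-\Gamma|\lesssim\eta^{\delta_0}X,\qquad
\big|\hat{\tilde G}-\hat G^2/A\big|\lesssim\eta^{\delta_0}XT.
\end{equation}

Let $\mu$ be the uniform distribution on a centered spatial cube of side comparable to
$\eta^{\delta_0/d}r$. In $I,I',I_1/A,I_2/A$, replace $j$ by $j*\mu$. This amounts to
replacing one factor $G$ in the second argument by $G*\mu$. By \eqref{Ibd}, \eqref{l2}
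and Lemma~\ref{lem:reg}, each of the four quantities changes by
\[
O\big(\|j\|_\infty X^2\|G-G*\mu\|_1\big)=O(\lambda\eta^\delta).
\]
After this replacement we use Parseval's identity and the bounds
\[
\int|\hat j\hat\mu|\,\dd k\lesssim\|j\|_2\|\mu\|_2\lesssim\eta^{-\delta_0/2}\|j\|_\infty,
\qquad\sup_k\int\big(|\hat G|^2+|\Gamma|^2\big)\dd\theta\lesssim\frac{X^2}T.
\]
With \eqref{interp}, these prove the first two assertions. They also allow us to replace
$\hat G$ by $\Gamma$ in $I_1/A$, at a cost of $O(\lambda\eta^\delta)$.

The $n$th coefficient of $\Gamma^2$ is $A^2(n+1)(1+Aa)^{-n-2}$. Summing the products of
consecutive coefficients evaluates the integral over $\theta$, and gives
\begin{equation}\label{Iint}
I=\int_{[-\pi,\pi]^d}\frac{\hat j(k)\hat\mu(k)}{4a(k)^3}\,
\frac{1+Aa(k)}{(1+Aa(k)/2)^3}\,\frac{\dd k}{(2\pi)^d}+O(\lambda\eta^\delta).
\end{equation}
Substitute $k/r$ for $k$. The second fraction lies in $(0,1]$ and tends to $1$. By
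\eqref{psilow},
\[
\big(e^sa(k/r)\big)^{-3}\lesssim(1+|k|)^{-3\alpha}+e^{-3(s-s_0)}.
\]
The first term is integrable, since $3\alpha>d$. The integral of the second over
$[-\pi r,\pi r]^d$ tends to zero exponentially in $s$. Since
$|1-\hat\mu(k/r)|\lesssim\min\{1,\eta^{\delta_0/d}|k|\}$, we may remove $\hat\mu$ from
\eqref{Iint} at a cost of $O(\lambda\eta^\delta)$.

By \eqref{valpha}, $D$ is in the domain of normal attraction of an isotropic stable law.
The classical convergence criterion for infinitely divisible limits \cite[Chapter~15]{K}
then says that the measures $r^\alpha\sum_xD(x)\delta_{x/r}$ converge vaguely on
$\mR^d\setminus\{0\}$ to a positive multiple of $|x|^{-d-\alpha}\dd x$. By \eqref{tail},
we may test this convergence against bounded continuous functions that are $O(|x|^2)$.
Consequently $r^{-d}e^{2s}\to\lambda'\asymp\lambda$, and
\[
e^s\hat j(k/r)\to\hat\rho(k),\qquad
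e^s\psi_s(k/r)\to\Psi(k)=
\frac{\int(1-\cos k\cdot x)\phi(|x|)|x|^{-d-\alpha}\dd x}
{\int(1-\phi(|x|))|x|^{-d-\alpha}\dd x},
\]
where $\rho$ is the probability density proportional to $|x|^{1-d-\alpha}|\phi'(|x|)|$.
Dominated convergence gives the last assertion, with
\[
I_\infty=\frac{\lambda'}4\int_{\mR^d}\frac{\hat\rho(k)}{(1+\Psi(k))^3}\,
\frac{\dd k}{(2\pi)^d}.
\]
This integral does not depend on $L$. To see that it is positive, consider the L\'evy
process with exponent $\Psi$ at an independent Gamma$(3)$ time. Its characteristic
function is $(1+\Psi)^{-3}$, so it has a continuous density, and its support is $\mR^d$.
The integral is that of $\rho$ against this density.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp2}]
By Lemmas~\ref{lem:upper} and~\ref{lem:tree} and by \eqref{bracket}, we may replace the
functions $H$ in \eqref{exact} by the corresponding sums of $V^{N-2}\Delta_S$. Each term
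changes by $O(\eta^\delta\lambda V^2A)$. Summing over the edges outside the loop, we find
\begin{align*}
\sum_{S\in\cA_{\xv}}\langle\Delta_S\rangle&=X^2I_0,&
\sum_{S\in\cA_{\xv}}\langle\bar n\Delta_S\rangle&=X^2\big((2T-1)I_0+I\big),\\
\sum_{S\in\cA'}\langle\Delta_S\rangle&=X^4I_0+2X^3I_2,&
\sum_{S\in\cA_{\xv,\bv}}\langle\Delta_S\rangle&=X^4I_0+X^3(I_1+I_2).
\end{align*}
The terms proportional to $XI_0$ cancel in both equations of \eqref{exact}. What remains
is
\[
\frac{\dot A}A=V^2A\big(I-I_0+O(\lambda\eta^\delta)\big),\qquad
\frac{\dot V}V=-V^2A\Big(\frac{2I_1+4I_2}A+O(\lambda\eta^\delta)\Big).
\]
By Lemma~\ref{lem:loops} and the identity $I=2I'+I_0$, we have $I\asymp\lambda$ and
\begin{equation}\label{flow}
\frac{\dot A}A=V^2AI\big(1+O(\eta^\delta)\big),\qquad
\frac{\dot V}V=-4V^2AI\big(1+O(\eta^\delta)\big).
\end{equation}
Since $\eta=\lambda/A\le\lambda$ is small, $A$ is eventually increasing, and
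\[
\big|\partial_s\log(VA^4)\big|\lesssim A^{-1-\delta}\dot A.
\]
The right-hand side is integrable, so $VA^4$ has a limit $V_*\in(0,\infty)$. The first
equation in \eqref{flow} can be written as
\[
\partial_sA^7=7(VA^4)^2I\big(1+O(\eta^\delta)\big).
\]
This is bounded away from zero for large $s$. Hence $A\to\infty$ and $\eta\to0$, and so
$\partial_sA^7\to7V_*^2I_\infty$. The proposition follows, with
$A_*=(7V_*^2I_\infty)^{1/7}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AN} M. Aizenman and C.M. Newman. Tree graph inequalities and critical behavior
in percolation models. \emph{J. Stat. Phys.} \textbf{36} (1984): 107--143.
\bibitem{CS1} L.-C. Chen and A. Sakai. Critical behavior and the limit distribution for
long-range oriented percolation. I. \emph{Probab. Theory Relat. Fields} \textbf{142}
(2008): 151--188.
\bibitem{CS2} L.-C. Chen and A. Sakai. Critical behavior and the limit distribution for
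long-range oriented percolation. II: Spatial correlation. \emph{Probab. Theory Relat.
Fields} \textbf{145} (2009): 435--458.
\bibitem{CS3} L.-C. Chen and A. Sakai. Asymptotic behavior of the gyration radius for
long-range self-avoiding walk and long-range oriented percolation. \emph{Ann. Probab.}
\textbf{39} (2011): 507--548.
\bibitem{G} G. Grimmett. \emph{Percolation}, 2nd ed. Springer (1999).
\bibitem{HS} R. van der Hofstad and G. Slade. A generalised inductive approach to the
lace expansion. \emph{Probab. Theory Relat. Fields} \textbf{122} (2002): 389--430.
\bibitem{H1} T. Hutchcroft. Critical long-range percolation I: High effective dimension.
arXiv:2508.18807.
\bibitem{H3} T. Hutchcroft. Critical long-range percolation III: The upper critical
dimension. arXiv:2508.18809.
\bibitem{JOWH} H.K. Janssen, K. Oerding, F. van Wijland and H.J. Hilhorst. L\'evy-flight
spreading of epidemic processes leading to percolating clusters. \emph{Eur. Phys. J. B}
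\textbf{7} (1999): 137--145.
\bibitem{JS} H.K. Janssen and O. Stenull. Field theory of directed percolation with
long-range spreading. \emph{Phys. Rev. E} \textbf{78} (2008): 061117. arXiv:0809.2344.
\bibitem{K} O. Kallenberg. \emph{Foundations of Modern Probability}, 2nd ed. Springer
(2002).
\bibitem{NY} B.G. Nguyen and W.-S. Yang. Gaussian limit for critical oriented percolation
in high dimensions. \emph{J. Stat. Phys.} \textbf{78} (1995): 841--876.
\bibitem{SS} A. Sturm and J.M. Swart. Subcritical contact processes seen from a typical
infected site. arXiv:1110.4777.
\end{thebibliography}

\end{document}
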